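\documentclass[10pt]{article}

\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Expect}{\mathbb{E}}
\newcommand{\Ent}{\mathbf{H}}
\newcommand{\Inf}{\mathbf{I}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title{The complexity and probability of enumerable sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
  An enumerable set $A$ can be measured by the complexity $I(A)$
  of the simplest program enumerating it,
  or by the minus logarithm $H(A)$ of the probability
  that the universal probabilistic machine enumerates it.
  Solovay proved in 1977 that $I\le3H+O(\log H)$,
  and Vereshchagin replaced 3 by 2 for finite sets.
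  This paper shows that the optimal coefficient is 1:
  all enumerable sets, finite or infinite,
  satisfy $I(A)\le H(A)+O(H(A)^{3/4}+1)$.
  The proof cuts the run of the machine wherever enough probability has passed,
  and it reuses deterministic enumerations along these cuts.
\end{abstract}

\section{Introduction}
\label{sec:intro}

In 1956 de Leeuw, Moore, Shannon, and Shapiro \cite{LMSS}
proved that a set enumerated with positive probability
by a machine tossing a fair coin
can also be enumerated without the coin.
Twenty years later Chaitin \cite{Chaitin} considered the quantitative side of this result.
Let $I(A)$ be the complexity of enumerating a set $A$,
and let $2^{-H(A)}$ be the probability that the universal machine enumerates $A$.
It is easy to see that $H\le I+O(1)$.
How large can $I$ be in terms of $H$?

For machines that print one object and halt,
the two analogous quantities agree to within a constant by the coding theorem
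(see, e.g., \cite[Chap.~4]{SUV}).
An enumerating machine, however, never announces that it has finished,
and the probability collected by one set can later move to larger sets.
Solovay \cite{Solovay} proved
\begin{equation}\label{eq:Solovay}
  I(A)\le3H(A)+O(\log H(A)),
\end{equation}
and Vereshchagin \cite{Vereshchagin} lowered the coefficient to 2 for finite $A$;
see also \cite{DH}.
Both proofs rest on a game due to Martin.
Ageev \cite{Ageev} established a quadratic lower bound for that game,
so that it cannot give a coefficient below 2.
To our knowledge, no coefficient below 2 has been obtained even for finite sets,
and the optimal coefficient has remained unknown.
We show that it is 1.

A related comparison appears in Vovk's paper \cite{Vovk},
which compares descriptions by sets with descriptions by probability measures
in a structure-free setting,
where no length parameter is available to absorb error terms.
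Its upper bounds for probability measures come from halting cuts,
a technique also used by Epstein and Levin \cite{EL}.
The run of the universal machine is cut
at the moments when prescribed amounts of probability have accumulated.
Such cuts are few, and little probability lies beyond them.

Chaitin's problem is structure-free as well,
since neither the elements of $A$ nor the running time are bounded.
Here the same probability can move infinitely often,
and so there may be infinitely many cuts.
But since each cut carries a large amount of probability,
the cuts can be arranged in few chains, and this turns out to be enough.
What the cuts miss can be split into small groups and handled by induction.
Our cuts resemble those of \cite{Vovk};
none of its theorems is needed.

The main result is stated in Sect.~\ref{sec:main}.
Section~\ref{sec:game} describes the game behind it
and a stronger statement suitable for induction.
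The longer proofs are in Appendix~\ref{app:proofs},
which opens with an account of the techniques and their origins.

We set $\N:=\{0,1,\dots\}$ and write $\log$ for binary logarithm
and $K$ for prefix complexity.
Shannon entropy and mutual information, in bits, are $\Ent$ and $\Inf$.
``Enumerable'' means computably enumerable.

\section{The complexity and probability of enumerable sets}
\label{sec:main}

Fix a G\"odel numbering of the enumerable subsets of $\N$,
and let $I(A)$ be the least $K(i)$ over the numbers $i$ of $A$.
A \emph{probabilistic enumerator} is an algorithm
that reads a sequence $\omega$ of independent fair bits
and enumerates a set $S_\omega\subseteq\N$.
We fix a universal one,
which simulates every probabilistic enumerator with positive probability,
and set $H(A):=-\log\Prob(S_\omega=A)$.

\begin{theorem}\label{thm:main}
  There is a constant $c$ such that, for all enumerable $A\subseteq\N$,
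  \[
    H(A)-c\le I(A)\le H(A)+cH(A)^{3/4}+c.
  \]
\end{theorem}

In particular, $I(A)/H(A)\to1$ as $H(A)\to\infty$.
The upper bound comes from the following statement,
which does not mention complexity.

\begin{theorem}\label{thm:list}
  There is a constant $c$ with the following property.
  Given a probabilistic enumerator and a power of two $k\ge2$,
  we can compute a list of at most $k2^{c(\log k)^{3/4}}$ programs
  such that every $A$ with $\Prob(S_\omega=A)>1/k$
  is enumerated by one of them.
\end{theorem}

There may be $k-1$ such sets $A$,
and so the length $k^{1+o(1)}$ of the list has the best possible exponent.
Solovay's and Vereshchagin's bounds correspond to the exponents 3 and 2.
Theorem~\ref{thm:list} is proved in Sect.~\ref{app:list}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
  For the lower bound, consider the enumerator that reads a self-delimiting description
  of a number $i$ and enumerates the $i$th set.
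  For the upper bound, set $j:=\lfloor H(A)\rfloor+1$
  and apply Theorem~\ref{thm:list} to $k:=2^j$.
  A program for $A$ is determined by $j$ and its place in the list,
  which takes $j+O(j^{3/4})$ bits.
\end{proof}

\section{The flow game}
\label{sec:game}

The \emph{flow game} with initial weight $n$ is played by Alice and Bob;
all numbers in it are rational.
At first there is one node, the root, which holds weight $n$.
Alice's move, called an \emph{event}, creates a new node
and transfers to it weight exactly 1, collected from the existing nodes.
We write $u\le v$ if $u=v$ or a sequence of positive transfers leads from $u$ to $v$.
Bob keeps tokens on the nodes.
In reply to an event he may put new tokens on the new node
and move any token from its node $u$ to any $v\ge u$.
After his reply the new node must carry a token.
In our application the nodes are finite sets,
the weight is rescaled probability,
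and the tokens are deterministic enumerations.

\begin{theorem}\label{thm:game}
  There is a constant $c$ such that, for each integer $k\ge2$,
  Bob has a strategy, computable uniformly in $k$,
  that uses at most $k2^{c(\log k)^{3/4}}$ tokens
  in the flow game with initial weight $k$.
\end{theorem}

The bound does not depend on the number of events.
It should be compared with the following result,
the only nonelementary one that we use.
The \emph{width} of a partial order is the largest size of its antichains.

\begin{proposition}[Felsner \cite{Felsner}]\label{prop:Felsner}
  Suppose a partial order of width at most $w$ is presented element by element,
  each element being maximal when it arrives.
  There is an algorithm that assigns each element, on arrival and irrevocably,
  to one of $w(w+1)/2$ chains.
\end{proposition}

The nodes of the flow game form an order of width at most $k$,
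so $k(k+1)/2$ tokens suffice.
Felsner's bound is tight for general orders,
and so a better strategy has to use the weights.
It also has to use the transitivity of $\le$,
which is absent from Martin's game.

\subsection*{A stronger version}

For the induction we need the \emph{extended game}.
Each token now has a \emph{counter}, which is 0 for a new token
and is kept when the token moves.
Alice has two further kinds of moves, and Bob moves no tokens in reply to them.
\begin{itemize}
\item
  She may \emph{withdraw} weight $x$ from a node $v$; this weight leaves the game.
  Bob then increases the counters of some tokens at nodes $u\le v$.
  A token disappears when its counter reaches 1.
\item
  She may \emph{confiscate} any token, which then disappears.
\end{itemize}
Bob's strategy is a \emph{$(C,\delta)$-strategy} if
\begin{itemize}
\item
  a withdrawal of weight $x$ increases the counters by at most $Cx$ in total;
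\item
  after each reply, the number of tokens is at most $C$ times the remaining weight;
\item
  no tokens are left once the remaining weight is less than $\delta$.
\end{itemize}

\begin{theorem}\label{thm:extended}
  There is a constant $c$ such that, for each integer $k\ge2$,
  Bob has a $(2^{c(\log k)^{3/4}},\delta)$-strategy, for some $\delta=\delta(k)>0$,
  in the extended game with initial weight $k$.
  The strategy is computable uniformly in $k$.
\end{theorem}

If Alice plays only events, no token disappears, and we obtain Theorem~\ref{thm:game}.
The proof of Theorem~\ref{thm:extended} occupies
Sects.~\ref{app:induction}--\ref{app:tokens}.

\section{Conclusion}

The coding theorem holds for enumerable sets to first order:
a set enumerated with probability $2^{-H}$
has a deterministic description of length $(1+o(1))H$.
This determines the coefficient in \eqref{eq:Solovay}.
The optimal remainder is not determined.
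Our $O(H^{3/4})$ results from balancing two losses in the induction,
and we do not know whether it can be replaced by $O(\log H)$.

\appendix
\section{Proofs}
\label{app:proofs}

The reduction to a game follows the approach of \cite{Solovay,Vereshchagin},
with Egorov's argument taking care of infinite sets.
In the game, Bob divides the weight into small teams,
each of which plays a smaller copy of the game.
Tokens that the teams leave behind are moved to cuts,
our counterpart of the halting cuts of \cite{Vovk,EL}.
The cuts form few chains,
and within a chain fractional shares in tokens can be exchanged for a whole token without loss.

It has to be shown that no part of the weight
is tied up in too many teams at once.
For this we use the slow growth of entropy along a Markov chain
(cf.\ \cite{KV}),
conditionally independent resampling
as in the entropic Balog--Szemer\'edi--Gowers lemma \cite{Tao},
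and a level-set argument in the style of \cite{LS}.
The rule for choosing which token to move to a cut
is a variant of the cup game of \cite{DS}.

\subsection{Proof of Theorem~\ref{thm:list}}
\label{app:list}

Let $S_{\omega,s}$ be the part of $S_\omega$ enumerated in $s$ steps.
We play for Alice against the strategy of Theorem~\ref{thm:game}.
Each $\omega$ is located at a node, initially the root,
and the weight of a node is $k$ times the probability of the clopen set located there.
Each $\omega$ also has a level $m(\omega)$, initially 0.

At stage $s$ we look for the least $m\le s$ such that,
for some $S\subseteq[0,m)$, the clopen set
\begin{equation}\label{eq:candidate}
  \{\omega\mid m(\omega)<m,\ S_{\omega,s}\cap[0,m)=S\}
\end{equation}
has probability at least $1/k$.
If there is one, we move a clopen subset of probability exactly $1/k$ to a new node,
label the node with $S$, and set $m(\omega):=m$ on this subset.
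Labels increase along transfers, and so along $\le$.
We let each token enumerate the union of the labels of the nodes that it visits.
This gives the list of programs.
Events with the same $m$ involve disjoint sets of $\omega$,
so that each $m$ is used at most $k$ times.

Let $\Prob(S_\omega=A)>1/k$.
For a sufficiently fast growing sequence $s_1,s_2,\dots$,
the set $G$ of all $\omega$ such that $S_\omega=A$
and $S_{\omega,s_m}\supseteq A\cap[0,m)$ for all $m$
still has probability greater than $1/k$.
Suppose that only finitely many events involve points of $G$.
Then the levels on $G$ stay below some $m$,
and at all late stages the set \eqref{eq:candidate} with $S=A\cap[0,m)$ contains $G$.
This produces infinitely many events of level at most $m$, which is impossible.

Hence infinitely many events involve points of $G$.
Their labels are subsets of $A$,
and, for each $m$, all but finitely many of these labels contain $A\cap[0,m)$.
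Some token visits infinitely many of these nodes, and it enumerates exactly $A$.

\subsection{Proof of Theorem~\ref{thm:extended}: the induction}
\label{app:induction}

We regard the weight as a fluid.
When Alice takes part of the weight of a node,
all portions of the fluid at that node lose the same fraction.
Thus each \emph{particle} of the fluid follows an increasing path of nodes,
and the future of a particle that has reached a node is independent of its past.
The \emph{weight above} $b$ is the current weight of the nodes $v\ge b$.
Only withdrawals can decrease it.

\begin{lemma}\label{lem:base}
  Let $N\ge1$ be an integer.
  Bob has a $(2N^2,1/2)$-strategy for each initial weight $n\le N$.
\end{lemma}

\begin{proof}
  Incomparable nodes are visited by disjoint sets of particles,
  so the width is at most $N$.
  Bob splits the events into at most $N^2$ chains by Proposition~\ref{prop:Felsner}
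  and uses one token for each chain,
  replacing it at the next event of the chain if it has disappeared.
  When weight $x$ is withdrawn from $v$,
  he adds $2x$ to the counters of all tokens at nodes $u\le v$.
  The weight above a token is at least 1 when it is placed.
  Therefore, no tokens are left when the remaining weight is less than $1/2$,
  and the other two requirements are clear.
\end{proof}

This lemma covers any bounded range of $k$, so let $k$ be large.
Set
\begin{gather*}
  r:=\lceil\sqrt{\log k}\rceil,\quad
  T:=4^r,\quad
  R:=T^3,\quad
  \epsilon:=\frac{1}{16T},\quad
  \lambda:=20\lceil\log k\rceil,\\
  a:=r+6,\quad
  \kappa:=2^{16(3a+1)},\quad
  \beta:=\frac{1}{64\kappa},\quad
  \gamma:=\frac{\beta}{2},\quad
  F:=2^{2a+1}(2/\beta)^4.
\end{gather*}
All these numbers and their inverses are at most $2^{O(\sqrt{\log k})}$.
We also set
\[
  B:=2^{\lceil(\log k)^{3/4}\rceil},\qquad W:=B^4,
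\]
and we have $B\ge4RFT/\gamma$ for large $k$.

\begin{lemma}\label{lem:step}
  Let $B^2\le n\le k$ and $\delta\le1/(4W)$.
  Suppose Bob has a $(C,\delta)$-strategy for each initial weight at most $n/B$,
  and suppose that
  \begin{equation}\label{eq:L}
    L:=2B^7/\delta+2\lambda FC/\gamma
  \end{equation}
  is at most $k$.
  Then he has a $(20RL,\delta/(4RF))$-strategy for the initial weight $n$.
  The construction is effective.
\end{lemma}

To deduce the theorem, start from $C_0:=2B^4$ and $\delta_0:=1/(4W)$,
which work for $n\le B^2$ by Lemma~\ref{lem:base}.
Each application of Lemma~\ref{lem:step} extends the range of $n$ by a factor of $B$,
so that we reach $k$ in at most $(\log k)^{1/4}$ steps.
After $i$ steps,
\[
  1/\delta_i=4W(4RF)^i,
  \qquad
  C_i\le B^{11}2^{O(i\sqrt{\log k})}.
\]
Hence $C_i\le2^{O((\log k)^{3/4})}$ throughout,
which also ensures $L\le k$.

The rest of the appendix proves Lemma~\ref{lem:step}.
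We set
\[
  M:=\frac{n}{2BF},\qquad\mu:=\frac{\delta}{2F}.
\]

\subsection{Cuts and lanes}
\label{app:cuts}

Bob will \emph{mark} some nodes at their creation, by rule (R1) below.
A \emph{trace from} a marked node $v$ is a pair consisting of $v$
and a particle that has visited $v$;
the traces from $v$ have total weight 1.
A trace is \emph{open} at first, and it stops being open in one of two ways.
\begin{itemize}
\item
  An open trace from $v$ becomes \emph{settled} when its particle is withdrawn,
  or when Bob makes a \emph{cut} at a node $b\ge v$ while the particle is above $b$.
  Let $\theta(v)$ be the weight of the settled traces from $v$.
  The node $v$ is \emph{cleared} if $\theta(v)\ge\gamma$.
\item
  At the end of a cut or withdrawal, an open trace from $v$ is \emph{dropped}
  if $v$, or a later marked node on the path of its particle, is cleared.
\end{itemize}
A trace from $v$ is \emph{recent}
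if $v$ is among the last $T$ marked nodes visited by its particle.
A node $b$ is \emph{heavy} if a cut at $b$ would settle recent traces of weight at least $M$.
Bob ends his reply to each event by cutting at heavy nodes, one at a time, until none is left.

\begin{lemma}\label{lem:cuts}
  \begin{itemize}
  \item[(a)]
    At the time of a cut at $b$, the weight above $b$ is at least $n/B^2\ge1$.
  \item[(b)]
    Each cut can be assigned, when it is made, to one of $W$ \emph{lanes},
    so that the nodes of the successive cuts in a lane increase in the wide sense.
  \item[(c)]
    The open traces from $v$ have weight at least $1-\theta(v)/\gamma$.
  \end{itemize}
\end{lemma}

\begin{proof}
  A particle has at most $T$ recent traces, and $M/T\ge n/B^2$. This gives (a).

  For (b), say that a cut at $b$ precedes a later cut at $b'$ if $b\le b'$.
  Take an antichain of cuts and a particle,
  and let the first cut of the antichain that settles a recent trace of this particle be at $b$.
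  If the particle visits $v$ afterwards, then $b\le v$,
  and so no cut of the antichain is made later at a node $b'\ge v$.
  Hence each recent trace of this particle settled by the antichain
  existed, and was recent, at the time of that first cut.
  There are at most $T$ such traces.
  The antichain therefore has at most $Tn/M\le B^2$ elements,
  and Proposition~\ref{prop:Felsner} applies.

  For (c) we may assume that $v$ is not cleared.
  Consider the traces from $v$ that are not open.
  Those whose paths contain no cleared node after $v$ are all settled.
  Group the others by the first cleared node $u$ after $v$ and by the path from $v$ to $u$.
  In each group, the corresponding trace from $u$ is settled
  for a fraction $\theta(u)\ge\gamma$ of the particles.
  When that happened, no marked node on the path from $v$ on was cleared,
  and so the trace from $v$ was settled then or earlier.
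  Thus at least a fraction $\gamma$ of the non-open traces from $v$ are settled.
\end{proof}

\subsection{Slots and teams}
\label{app:slots}

The objects of this section are Bob's bookkeeping; they do not depend on the tokens.
Each unit of weight carries $R$ units of \emph{ordinary slots},
a second fluid that moves, and is withdrawn, by the same proportional rule.
Each lane also has a \emph{reserve} of slots, initially empty,
which moves in the same way between the cuts of that lane.

A slot is \emph{free}, \emph{started}, or a member of a \emph{team};
a member is \emph{active}, \emph{retired}, or \emph{pending}.
Initially all slots are free.
Each team has a node called its \emph{base}.
The \emph{types} are the $r$ numbers $1,4,\dots,T/4$.
After an event $e$, Bob applies (R1), (R2), and (R3), in this order.

\begin{itemize}
\item[(R1)]
  If the active members of some team that arrive at $e$ weigh at least $1/F$,
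  one such team \emph{serves} $e$.
  Otherwise $e$ is marked, and three things happen.
  \begin{itemize}
  \item
    Free ordinary slots of weight 1 at $e$ form a team with base $e$.
    It serves $e$, and then its members retire at $e$.
  \item
    For each type $t$, free ordinary slots of weight 1 at $e$ are started with type $t$.
    For such a slot, $Y_0=e,Y_1,Y_2,\dots$ denote the marked nodes that it visits from now on.
  \item
    Among the slots of type $t$ with $Y_{4t}=e$,
    the active members retire at $e$, and those that have not joined a team become free.
  \end{itemize}
\item[(R2)]
  A started slot of type $t$ is \emph{available}
  if it has reached $Y_{2t}$, has not reached $Y_{4t}$, and has not joined a team.
  A set of available slots of type $t$ and of positive weight is \emph{regular with base $w$} if
  \begin{itemize}
  \item
    all of them satisfy $Y_0\le w\le Y_{2t}$;
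  \item
    for each node $v$, those with $Y_0=v$ weigh either 0 or at least $\beta$,
    and the same holds for those with $Y_{2t}=v$.
  \end{itemize}
  While there is a regular set of weight at most $2M$,
  Bob makes it a team of active members with the corresponding base.
\item[(R3)]
  Bob makes his cuts.
  A member retired at $v$ moves like a trace from $v$,
  and we call it open, settled, or dropped accordingly.
  At a cut at $b$, the reserve of its lane is topped up to weight $n/B^6$ with new free slots
  and is spread evenly over the weight above $b$.
  Each member settled by the cut then exchanges roles with a free slot of this reserve:
  the ordinary slot becomes free, and the reserve slot becomes a pending member of the team.
  This is done gradually.
  Whenever the pending members of one team in this reserve reach weight $1/L$,
  they leave the team as a \emph{batch} and become free.
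\item[(R4)]
  Withdrawn slots leave their teams.
  At the end of each cut or withdrawal,
  the dropped members and the open members retired at nodes $v$ with $\theta(v)\ge\gamma/2$
  leave their teams and become free.
  A team is dissolved as soon as its weight falls below $\mu$,
  and its members become free.
\end{itemize}

At any moment the slots consist of finitely many portions with equal histories and rational weights.
Regular sets can be found by finite search and linear programming,
and each weighs at least $\beta$.
Thus the rules are effective and terminate.

By Lemma~\ref{lem:cuts}(a),
a reserve has at most $1/W$ units of slots per unit of weight at each node.
Hence
\begin{equation}\label{eq:density}
  \text{each node has at most $2R$ units of slots per unit of weight.}
\end{equation}
It follows that there are at most $2Rn/\mu\le Bn/\delta$ teams at any time.
The pending members in a reserve therefore weigh at most $Bn/(\delta L)\le n/(2B^6)$,
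and (R3) always finds free reserve slots.

\subsection{The supply of free slots}
\label{app:free}

We show that (R1) can always be carried out.
Suppose the rules have been followed so far, and consider a moment between two moves.
For marked $u$ and $v$, let $P(u,v)$ be the weight of the particles
that visit $u$ and whose next marked node is $v$.
All row and column sums of $P$ are at most 1.
The slots started with type $t$ whose marked nodes are $y_0,\dots,y_j$
weigh $P(y_0,y_1)\cdots P(y_{j-1},y_j)$.
Let $V$ be the set of marked nodes that are not cleared.

\begin{lemma}\label{lem:leak}
  Every nonempty $X\subseteq V$ satisfies
  $\sum_{u,v\in X}P(u,v)<(1-\epsilon)|X|$.
\end{lemma}

\begin{proof}
  Suppose not. We derive a contradiction in four steps.

  \emph{Step 1: a chain with slowly growing entropy.}
  Identify $X$ with $\{1,\dots,|X|\}$ in the order of creation.
  Complete the restriction of $P$ to $X$ to a doubly stochastic matrix
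  by coupling the row deficits and the column deficits monotonically.
  We call the added transitions \emph{artificial} and the others \emph{genuine}.
  Let $Y_0,Y_1,\dots$ be the resulting Markov chain, with $Y_0$ uniform on $X$.
  Each step is artificial with probability at most $\epsilon$.

  The genuine transitions across the gap between $i$ and $i+1$
  all go forward and weigh at most $n$, since they are made by distinct particles.
  The artificial ones cross this gap in one direction only,
  and the net flow across it is zero.
  Hence $\Expect|Y_1-Y_0|\le2n$ and $\Expect|Y_T-Y_0|\le2nT$.
  An integer random variable whose mean absolute value is at most $m\ge1$
  has entropy at most $\log m+3$
  (compare it with the distribution proportional to $2^{-|i|/m}$).
  The function $h(t):=\Ent(Y_t\mid Y_0)=\Ent(Y_0\mid Y_t)$ is nondecreasing,
  and we obtain $h(T)\le\log(2nT)+3\le ra$.
  So we can fix a type $t$ with
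  \begin{equation}\label{eq:stagnation}
    h(4t)-h(t)\le a.
  \end{equation}

  With probability at least $15/16$, the first $4t$ steps are genuine.
  In this case choose a random slot among those started with type $t$
  whose marked nodes are $Y_0,\dots,Y_{4t}$,
  and let $\Gamma$ be the team that it joined as a result of this start.
  Set $\Gamma:=*$ if it joined none, or if one of the steps is artificial.

  \emph{Step 2: $\Prob(\Gamma=*)>1/2$.}
  By regularity, at most $1/\beta$ teams are possible given $Y_0$,
  and at most $1/\beta$ given $Y_{2t}$.
  Since $\Inf(Y_0;Y_{2t}\mid Y_{4t})=h(4t)-h(2t)\le a$,
  \begin{align*}
    \Ent(\Gamma\mid Y_{4t})
    &\le
    \Ent(\Gamma\mid Y_{2t})+\Inf(\Gamma;Y_{2t}\mid Y_{4t})\\
    &\le
    \Ent(\Gamma\mid Y_{2t})+\Ent(\Gamma\mid Y_0)+\Inf(Y_0;Y_{2t}\mid Y_{4t})\\
    &\le
    2\log(2/\beta)+a
    <
    \tfrac12\log F.
  \end{align*}
  On the other hand, each team has conditional probability less than $1/F$ given $Y_{4t}=v$.
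  Indeed, if the team existed when $v$ was created,
  the slots in question were its active members arriving at $v$, and $v$ was marked.
  Otherwise they were its members when it was dissolved, and so they weigh less than $\mu<1/F$.
  Therefore, $\Ent(\Gamma\mid Y_{4t})\ge\Prob(\Gamma\ne*)\log F$, and the claim follows.

  \emph{Step 3: two intermediate nodes.}
  Set $\mathbf{Y}:=(Y_0,Y_{2t},Y_{4t})$.
  Given $\mathbf{Y}$, sample the first $4t$ steps of the chain afresh,
  independently of everything else.
  Let $Z=(w,w')$ be the nodes of the new path at times $t$ and $3t$.
  With probability at least $15/16$ the new path is genuine, and then
  \begin{equation}\label{eq:order}
    Y_0<w<Y_{2t}<w'<Y_{4t}
  \end{equation}
  in the order of the game.
  By the Markov property,
  \begin{gather*}
    \Ent(Z\mid\mathbf{Y})=4h(t)-2h(2t),\\
    \Ent(Z\mid Y_0)=h(t)+h(2t),\qquad
    \Ent(Z\mid Y_{2t})=2h(t).
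  \end{gather*}
  Write $p(z\mid\cdot)$ for the conditional probabilities of $Z=z$.
  By \eqref{eq:stagnation}, for $i\in\{0,2t\}$ the variable
  $\xi_i:=\log(p(Z\mid\mathbf{Y})/p(Z\mid Y_i))$ has mean at most $3a$.
  Its negative part has mean at most $\Expect2^{-\xi_i}\le1$.
  By Markov's inequality, each of the bounds
  \begin{equation}\label{eq:ratio}
    p(Z\mid\mathbf{Y})\le\kappa\,p(Z\mid Y_0),
    \qquad
    p(Z\mid\mathbf{Y})\le\kappa\,p(Z\mid Y_{2t})
  \end{equation}
  fails with probability at most $1/16$.
  Let $\mathcal{G}$ be the condition that the original path is genuine,
  $\Gamma=*$, and \eqref{eq:order}--\eqref{eq:ratio} hold.
  Then $\Prob(\mathcal{G})>1/2-4/16=1/4$.

  \emph{Step 4: a missed regular set.}
  For $z=(w,w')$ and $j\in\N$, let $\Phi_{z,j}$ consist of the slots started with type $t$
  that have $Y_0,\dots,Y_{4t}\in X$, joined no team,
  satisfy \eqref{eq:order}--\eqref{eq:ratio} with $Z=z$,
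  and have $2^{-j-1}<p(z\mid\mathbf{Y})\le2^{-j}$.
  Prune $\Phi_{z,j}$ by repeatedly deleting all its slots with a given value of $Y_0$,
  or of $Y_{2t}$, whenever they weigh less than $\beta$.
  If nothing is left, then the original weight of $\Phi_{z,j}$ is at most
  \[
    \beta\sum_{i\in\{0,2t\}}
    \left|\{v\in X\mid2^{-j}<2\kappa\,p(z\mid Y_i=v)\}\right|.
  \]
  If this happens for all $z$ and $j$, then multiplying by $2^{-j}/|X|$ and summing gives
  \[
    \Prob(\mathcal{G})
    \le
    \frac{\beta}{|X|}\sum_{i\in\{0,2t\}}\sum_{v\in X}\sum_z4\kappa\,p(z\mid Y_i=v)
    =
    8\beta\kappa
    =
    \frac18,
  \]
  contrary to Step~3.

  So pruning leaves a set $\Phi$ of positive weight for some $z=(w,w')$ and $j$.
  By \eqref{eq:order}, at the end of Bob's reply to the event $w'$
  all slots of $\Phi$ were available, and $\Phi$ was regular with base $w$.
  By (R2), its weight exceeds $2M$.
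  Each value $v$ of $Y_0$ in $\Phi$ accounts for weight at least $\beta=2\gamma$.
  The paths of these slots were, at that moment, paths of recent traces from $v$;
  they had passed no cleared node since $v$, and they had arrived above $w\ge v$.
  As $\theta(v)<\gamma$, at least half of these traces were open.
  Hence $w$ was heavy at the end of Bob's reply, a contradiction.
\end{proof}

\begin{lemma}\label{lem:free}
  The free ordinary slots arriving at any event weigh at least $r+1$.
\end{lemma}

\begin{proof}
  For $v\in V$, set $g(v):=1$ if $\theta(v)<\gamma/2$ and $g(v):=0$ otherwise.
  If $g(v)=1$, then by Lemma~\ref{lem:cuts}(c)
  the team formed at $v$ by (R1) still has open members of weight at least $1/2$.
  Hence $\sum_vg(v)\le N:=2Rk$.
  Define, in the order of creation,
  \[
    \ell(v):=g(v)+\sum_{u\in V}\ell(u)P(u,v),
    \qquad v\in V.
  \]
  At most $r+1$ units of slots retire at each marked node.
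  By (R4), the retired members arriving at the next event
  therefore weigh at most $(r+1)\max\ell$.
  The started slots and active members arriving there weigh at most $rT$.
  Since $R=T^3$ and $\log N=O(r^2)$,
  it suffices to prove $\max\ell=O(\epsilon^{-2}\log N)$.

  Add a dummy node $o$ with $\ell(o):=0$ and $P(o,v):=1-\sum_{u\in V}P(u,v)$.
  Let $s>0$ be such that $X_s:=\{v\in V\mid\ell(v)\ge s\}$ is nonempty.
  Summing the definition of $\ell$ over $X_s$, we get
  \[
    \sum_{v\in X_s}(\ell(v)-s)
    =
    \sum_{v\in X_s}g(v)+\sum_{u\in V\cup\{o\}}(\ell(u)-s)P(u,X_s).
  \]
  Since $P(u,X_s)\le1$ for $u\in X_s$, this implies
  \[
    \sum_{u\notin X_s}(s-\ell(u))P(u,X_s)\le\min(|X_s|,N).
  \]
  Set $\Delta:=(2/\epsilon)\min(1,N/|X_s|)$ and suppose $\Delta<s$.
  Then the flow into $X_s$ from outside $X_{s-\Delta}$ is at most $\epsilon|X_s|/2$.
  By Lemma~\ref{lem:leak}, the flow into $X_s$ from outside $X_s$ exceeds $\epsilon|X_s|$.
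  Hence $|X_{s-\Delta}|\ge(1+\epsilon/2)|X_s|$.

  Start from $s=\max\ell$ and keep replacing $s$ by $s-\Delta$.
  The decrements add up to at most
  \[
    \frac{2}{\epsilon}\sum_{i=0}^{\infty}\min\bigl(1,N(1+\epsilon/2)^{-i}\bigr)
    =
    O(\epsilon^{-2}\log N).
  \]
  If $\max\ell$ exceeded this sum, the sets $X_s$ would grow forever, whereas $V$ is finite.
\end{proof}

\subsection{Tokens and the end of the proof of Lemma~\ref{lem:step}}
\label{app:tokens}

\subsubsection*{Inner games}

For each team Bob runs an \emph{inner game},
in which he makes Alice's moves himself and replies by the given $(C,\delta)$-strategy.
Each unit of the team's slots contributes $F$ units of inner weight.
The initial inner weight is thus at most $F\max(2M,1)\le n/B$.
Alice's inner moves are as follows.
\begin{itemize}
\item
  When the team serves $e$, take active members of weight $1/F$ at $e$
  and transfer their inner weight to a new inner node, which we identify with $e$.
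\item
  When active members are withdrawn, withdraw their inner weight.
\item
  The members that retire at the same node $v$ form a \emph{cohort};
  a pending member belongs to the cohort of the member whose role it took.
  When weight $x$ of a cohort leaves in a batch or is withdrawn,
  withdraw $2Fx/\gamma$ of the cohort's inner weight, or all of it if less is left.
\end{itemize}
The order of an inner game is contained in the order of the real game,
so that the inner moves of tokens are legal real moves.
The base of a team, and the inner weight of its cohort retired at $v$, lie at nodes $u\le v$.

\begin{lemma}\label{lem:inner}
  A team of current weight $x$ has at most $2CFx$ inner tokens,
  and it has none if $x<\mu$.
\end{lemma}

\begin{proof}
  Consider a cohort of initial weight $g$.
  Let $o$ and $q$ be the weights of its open and pending members,
  and let $p$ be the weight that has left in batches or by withdrawal.
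  We claim that $o\ge g-2(p+q)/\gamma$.
  While $\theta(v)<\gamma/2$, we have $p+q=\theta(v)g$,
  and the claim follows from Lemma~\ref{lem:cuts}(c).
  Afterwards $p+q\ge\gamma g/2$, and the claim is trivial.
  It is also preserved within a cut or withdrawal,
  while weight passes from $o$ to $q$ and $p$.

  The cohort's inner weight is therefore
  $F\max(g-2p/\gamma,0)\le F(o+2q/\gamma)$.
  The team's pending members weigh at most $W/L$ in total,
  and $2W/(\gamma L)\le\mu$ by \eqref{eq:L}.
  So the total inner weight is at most $F(x+\mu)$.
  This is at most $2Fx$ if $x\ge\mu$, and less than $\delta$ otherwise.
\end{proof}

\subsubsection*{Shares}

Each real token either belongs to a team, as one of its inner tokens,
or lies in a lane, at the node of one of its cuts.
Tokens enter a lane at its latest cut,
so that those that entered earlier lie lower.
Each token has a \emph{value}, which is 1 for a new token and never increases.
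When a token in a lane disappears,
Bob keeps it in his records as a \emph{ghost}, with its position and value.
When a token of a team disappears from the real game,
it is confiscated in the inner game (if it is still there).

The value of each token or ghost in a lane is divided into \emph{shares},
which are held by teams and by slots outside teams.
Bob maintains two invariants.
\begin{itemize}
\item[(I1)]
  Slots outside teams hold at most $L$ in shares per unit of weight.
  For each team, its shares and the values of its tokens
  add up to at most $L$ times its weight.
\item[(I2)]
  A share in a token or ghost at $b$ can be held only by
  a team whose base is above $b$,
  a started slot with $Y_0\ge b$,
  a free ordinary slot located above $b$,
  or a free reserve slot of a lane whose latest cut is above $b$.
\end{itemize}
New reserve slots hold nothing.
In the exchange of roles in (R3), the ordinary slot takes over the reserve slot's shares.
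Slots forming a team give it their shares;
this respects (I2) because $Y_0\le w$ in (R2).
Four operations remain to be described.

\emph{Leaving a team.}
When members of weight $x$ leave other than in a batch,
Bob first makes the inner withdrawals, if any.
The leaving members then divide evenly $Lx$ of the team's shares,
or all of them if there are fewer.
In the first case (I1) is clearly preserved,
and in the second it follows from Lemma~\ref{lem:inner} and $L\ge2CF$.
All members are located above the base,
and the latest cut in the lane of a pending member is also above the base.
This gives (I2).
A team that is being dissolved has no tokens,
and by (I1) its members take all its shares.

\emph{Drawing a token.}
Suppose a team serves $e$ and the inner strategy asks for a new token.
If the team's shares in some lane total at least 1,
let $\sigma$ be the latest token or ghost of this lane in which it has a share.
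The team buys all other shares in $\sigma$,
paying with equal amounts of its shares in earlier tokens and ghosts of the same lane.
It has enough, because the value of $\sigma$ is at most 1.
The sellers receive shares that lie no higher than $\sigma$, so that (I2) is preserved.
Now $\sigma$ leaves the lane, and the team's shares have decreased by its value.
If $\sigma$ is a token, it lies below the base and hence below $e$,
and Bob uses it as the new inner token.
If it is a ghost, he deletes it and tries again.

If the team's shares in each lane total less than 1, Bob uses a new real token.
The team then has less than $W$ in shares and weight $x\ge1/F$.
By Lemma~\ref{lem:inner}, its shares and values total at most $W+2CFx\le Lx$.

\emph{Batches.}
Suppose a batch leaves during a cut at $b$.
It causes inner withdrawals of weight at most $2F/(\gamma L)$.
By \eqref{eq:L}, they increase the inner counters by at most $1/\lambda$ in total.
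The members of the batch were settled by cuts of the current lane,
and so all tokens whose counters increase lie below $b$.
For a token $\tau$ of the team, let $z(\tau)$ be the part of its inner counter
that is due to batches, including this one.
Among the tokens whose counters have just increased, if there are any,
Bob takes a token $\tau^*$ with the largest $z$.
He confiscates it in the inner game and moves it to $b$, into the lane.
The batch receives all shares in $\tau^*$,
and then the team's shares up to a total of 1 (or as many as there are).
Since the batch weighs $1/L$, the invariants are checked as for leaving a team.

We claim that always
\begin{equation}\label{eq:z}
  z(\tau)\le1/2.
\end{equation}
Consider the sum $\sum_\tau(e^{\lambda z(\tau)}-1)$ over the tokens of the team.
The increments caused by a batch raise it by at most $e^{\lambda z(\tau^*)}$,
and the removal of $\tau^*$ lowers it by $e^{\lambda z(\tau^*)}-1$.
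Nothing else raises it.
A team has at most $Ln\le k^2$ batches.
So $z\le\lambda^{-1}\ln(1+k^2)\le1/4$ between batches,
and $z\le1/4+1/\lambda$ within a batch.

\emph{Withdrawals.}
Suppose Alice withdraws weight $x$ from a node $v$.
The withdrawn members leave their teams,
and then all shares of the withdrawn slots are destroyed,
which lowers the corresponding values.
Let $y_j$ be the amount destroyed in lane $j$, and let $y:=\sum_jy_j$.
By \eqref{eq:density}, $y\le2RLx$.
For a token $\tau$ in a lane, let $d(\tau)$ be the total value of $\tau$
and of all later tokens and ghosts in that lane.
Set $D:=RL/W$.
Bob increases the real counters as follows.
\begin{itemize}
\item[(C1)]
  A token of a team gets twice the increment of its inner counter caused by this withdrawal.
\item[(C2)]
  A token in a lane gets twice the value that it has just lost.
\item[(C3)]
  Each token $\tau$ in lane $j$ that survives (C2), lies below $v$,
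  and now has $d(\tau)\le D$ gets a further $2x+2y_j/D$.
\end{itemize}
All these tokens lie below $v$, by (I2) and the definition of the inner withdrawals.
By \eqref{eq:z} and (C1), an inner counter can reach 1 only when the real counter does.
So the real and inner tokens of a team always agree.
By (C2), every real token has value greater than $1/2$.

\subsubsection*{Verification}

Every event is served by a team, whose inner strategy puts a token on the new node.
It remains to check the three requirements on a $(20RL,\delta/(4RF))$-strategy.

The increments in (C1) total at most $2C\cdot(2F/\gamma)\cdot2Rx\le4RLx$,
and those in (C2) total at most $2y\le4RLx$.
Rule (C3) affects at most $2D$ tokens in each lane,
so its increments total at most $4WDx+4y\le12RLx$.
The sum is at most $20RLx$.

Let $u$ be the remaining weight.
By (I1) and \eqref{eq:density}, all values add up to at most $2RLu$.
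Hence there are at most $4RLu$ tokens.

Finally, let $u<\delta/(4RF)$.
All slots together weigh less than $\mu$, so there are no teams.
Suppose a token $\tau$ remains in a lane, at a node $b$.
When it entered the lane, the weight above $b$ was at least 1.
Consider the period that starts with the last withdrawal taking this weight from at least 1 to less than 1.
No event and no cut occurs above $b$ in this period.
Therefore, $d(\tau)$ changes only through the destruction of shares,
and by (I2) this happens only in withdrawals from nodes above $b$.
At the end, $d(\tau)\le2RLu\le D/2$, since $u\le1/(4W)$.

If $d(\tau)\le D$ at the start of the period,
then (C3) applies to $\tau$ at all its withdrawals from above $b$,
and these weigh at least $1-u\ge1/2$.
Otherwise (C3) applies from the withdrawal that makes $d(\tau)\le D$ on,
and these withdrawals destroy at least $D/2$ in shares of this lane.
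In both cases the counter of $\tau$ reaches 1, a contradiction.
This completes the proofs of Lemma~\ref{lem:step} and Theorem~\ref{thm:extended}.

\begin{thebibliography}{99}

\bibitem{Ageev}
M.~Ageev.
Martin's game: a lower bound for the number of sets.
\emph{Theoretical Computer Science}, 289:871--876, 2002.

\bibitem{Chaitin}
G.~J. Chaitin.
Algorithmic entropy of sets.
\emph{Computers \& Mathematics with Applications}, 2:233--245, 1976.

\bibitem{LMSS}
K.~de Leeuw, E.~F. Moore, C.~E. Shannon, and N.~Shapiro.
Computability by probabilistic machines.
In \emph{Automata Studies}, pages 183--212. Princeton University Press, 1956.

\bibitem{DS}
P.~Dietz and D.~Sleator.
Two algorithms for maintaining order in a list.
In \emph{Proceedings of STOC}, pages 365--372, 1987.

\bibitem{DH}
R.~G. Downey and D.~R. Hirschfeldt.
\emph{Algorithmic Randomness and Complexity}.
Springer, 2010.

\bibitem{EL}
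S.~Epstein and L.~A. Levin.
Sets have simple members.
arXiv:1107.1458, 2011.

\bibitem{Felsner}
S.~Felsner.
On-line chain partitions of orders.
\emph{Theoretical Computer Science}, 175:283--292, 1997.

\bibitem{KV}
V.~A. Kaimanovich and A.~M. Vershik.
Random walks on discrete groups: boundary and entropy.
\emph{Annals of Probability}, 11:457--490, 1983.

\bibitem{LS}
L.~Lov\'asz and M.~Simonovits.
Random walks in a convex body and an improved volume algorithm.
\emph{Random Structures \& Algorithms}, 4:359--412, 1993.

\bibitem{SUV}
A.~Shen, V.~A. Uspensky, and N.~Vereshchagin.
\emph{Kolmogorov Complexity and Algorithmic Randomness}.
American Mathematical Society, 2017.

\bibitem{Solovay}
R.~M. Solovay.
On random r.e.\ sets.
In \emph{Non-Classical Logics, Model Theory and Computability},
pages 283--307. North-Holland, 1977.

\bibitem{Tao}
T.~Tao.
Sumset and inverse sumset theory for Shannon entropy.
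\emph{Combinatorics, Probability and Computing}, 19:603--639, 2010.

\bibitem{Vereshchagin}
N.~K. Vereshchagin.
Kolmogorov complexity of enumerating finite sets.
\emph{Information Processing Letters}, 103:34--39, 2007.

\bibitem{Vovk}
V.~Vovk.
The universal measure of nonstochastic objects.
arXiv:2608.27098, 2026.

\end{thebibliography}

\end{document}
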